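\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,esint}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Iq}{\mathcal A_Q}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\bn}{\mathbf n}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dirac}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

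\title{H\"older exponents of stationary $Q$-valued maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the H\"older exponent of a $Q$-valued map that is stationary for the Dirichlet energy depends on $Q$. In dimension two these maps are $C^{0,1/Q}$ and have gradient in $L^p$ for all $p<2Q/(Q-1)$, and both statements are sharp. In dimension three the optimal exponent has order $1/(Q^2\log Q)$. In every dimension it is at least a constant times $Q^{-3}$, and no power smaller than $3$ works in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^m$ be open, with $m\ge2$, and let $Q\ge2$. In the notation of \cite{DS}, a map $f=\sum_i\dirac{f_i}\in W^{1,2}(\Omega,\Iq(\R^n))$ is \emph{weakly stationary} if
\begin{equation}\label{eq:outer}
\int\sum_i Df_i:D\big[\psi(x,f_i(x))\big]\,dx=0
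\end{equation}
for all smooth $\psi(x,y)$, compactly supported in $x$, with $|D_y\psi|\le C$ and $|\psi|+|D_x\psi|\le C(1+|y|)$. It is \emph{stationary} if in addition
\begin{equation}\label{eq:inner}
\int T(f):DX=0\quad\forall X\in C_c^\infty(\Omega,\R^m),\qquad T(f):=|Df|^2\,\Id-2\sum_iDf_i^TDf_i .
\end{equation}

Minimizers of the Dirichlet energy satisfy both identities. They are H\"older continuous by Almgren's work \cite{Alm,DS}. For $m=2$ their optimal exponent is $1/Q$, and Spadaro \cite{Sp} found the optimal integrability of their gradient. For stationary maps in the plane, continuity is due to C.-C.~Lin \cite{Lin}. Hirsch and Spolaor \cite{HS} then obtained H\"older continuity with some exponent, and $Df\in L^p$ for some $p>2$, noting that their method does not reach the sharp $p$; see also \cite{Lin2}. Very recently Lee \cite{Lee} proved H\"older continuity for $m\ge3$. The exponent in \cite{Lee} comes from an argument by contradiction with $Q$ fixed, and is not quantified. In the scalar two-valued case, a result of Restrepo \cite{Res} upgrades any H\"older exponent to Lipschitz regularity.

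The purpose of this paper is to estimate the exponent for general $Q$. The natural guess is $1/Q$ in every dimension. We prove it for $m=2$, disprove it for every $m\ge3$, and give polynomial bounds that replace it.

\subsection{Main results}
We begin with the bound that holds in all dimensions. We do not know of an earlier polynomial bound for $m\ge3$, even for minimizers.

\begin{theorem}[Polynomial exponent]\label{thm:poly}
There are $c,C>0$, depending only on $m$, such that every stationary $f\in W^{1,2}(B_1,\Iq(\R^n))$, $B_1\subset\R^m$, satisfies
\[
\G(f(x),f(y))\le \frac C\alpha\,\|Df\|_{L^2(B_1)}\,|x-y|^{\alpha}\quad\forall x,y\in B_{1/2},\qquad\text{where }\ \alpha=\frac{c}{nQ^3}.
\]
\end{theorem}

In the plane, stationary maps have the same exponents as minimizers.

\begin{theorem}[Sharp planar regularity]\label{thm:2d}
Let $m=2$ and $2<p<\frac{2Q}{Q-1}$. Every stationary $f\in W^{1,2}(B_1,\Iq(\R^n))$ satisfies
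\[
[f]_{C^{0,1/Q}(B_{1/2})}+\|Df\|_{L^p(B_{1/2})}\le C(n,Q,p)\,\|Df\|_{L^2(B_1)} .
\]
\end{theorem}

The map $z\mapsto\sum_{w^Q=z}\dirac w$ shows that neither exponent can be improved. The next two theorems identify the order of the optimal exponent for $m=3$ and fixed $n$.

\begin{theorem}[Dimension three]\label{thm:3d}
There is an absolute constant $c>0$ such that, for $m=3$, every stationary $f\in W^{1,2}(B_1,\Iq(\R^n))$ satisfies
\[
[f]_{C^{0,\alpha}(B_{1/2})}\le C(n,Q)\,\|Df\|_{L^2(B_1)},\qquad\text{where }\ \alpha=\frac{c}{Q^2\log(nQ)} .
\]
\end{theorem}

\begin{theorem}[Examples of small degree]\label{thm:ex}
Let $m\ge3$ and $d=\lfloor\frac{m-1}2\rfloor$. For every $Q\ge Q_0(m)$ there is a nonzero stationary map $f\colon\R^m\to\Iq(\R)$, homogeneous of degree $\beta>0$, with
\[
\beta\le \frac{C}{Q^2\log Q}\quad\text{if }m=3,4,\qquad\qquad \beta\le C(m)\,Q^{-3+1/d}\quad\text{if }m\ge5 .
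\]
\end{theorem}

Such a map is not $C^{0,\alpha}$ for any $\alpha>\beta$. Hence the power $3$ in Theorem \ref{thm:poly} is the smallest one that is valid in all dimensions.

Theorem \ref{thm:poly} rests on an a priori estimate for single-valued maps. Call $u\in W^{1,2}_\loc(\Omega,\R^N)$ \emph{admissible} if $\Div T(u)=0$ and $\Delta u$ is a Radon measure. For a ball $B$ of radius $r$ set
\[
\Theta(B)=r^{2-m}\int_B|Du|^2,\qquad F(B)=r^{2-m}|\Delta u|(B),\qquad G(B)=r^{1-m}\int_B|Du| .
\]

\begin{theorem}[Energy--flux inequality]\label{thm:flux}
Let $m\ge3$ and $A\ge A_0(m)$. There is $K_0=K_0(m,A)$, independent of $N$, with the following property. If an admissible map satisfies
\begin{equation}\label{eq:HK}
\Theta(B)\le K\,F(2B)^2+A\,G(2B)^2\qquad\text{whenever }2B\Subset\Omega
\end{equation}
for some finite $K$, then it satisfies \eqref{eq:HK} with $K=K_0$.
\end{theorem}

\begin{remark}
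For fixed $m\ge4$ there is a gap between Theorems \ref{thm:poly} and \ref{thm:ex}, which we do not close. Our examples are not claimed to be minimizing, so they do not decide whether minimizers are $C^{0,1/Q}$ for $m\ge3$.
\end{remark}

\subsection{Relation with earlier proofs}
We use Lee's theorem as a qualitative input: it gives compactness, and it shows that $K$ in \eqref{eq:HK} is finite. Two parts of our argument also appear in \cite{Lee}. One is the description of $f$ by ordered coordinates and contact measures. The other is the way a logarithmic neck is excluded, through a harmonic height function and a normal dilation (Steps 5 and 6 of Section \ref{sec:flux}). The new point is to blow up maps that are almost extremal for \eqref{eq:HK}. The inequality itself then rules out concentration away from the neck, and no constant depends on $N$. We also use the analysis of defect measures of F.-H.~Lin \cite{FHL} and a covariance estimate of Naber and Valtorta \cite{NV}.

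Theorems \ref{thm:2d} and \ref{thm:3d} start from writing \eqref{eq:inner} as a double integral with a bounded kernel, as in the theory of vortex sheets that goes back to Delort \cite{Del}. In the plane we then move the contact measures onto rays, as in the classical $\cos\pi\rho$ theorem. Finite symmetry groups were used to construct homogeneous two-valued examples by Taubes and Wu \cite{TW}.

\section{Preliminaries and ordered maps}

Here we replace $f$ by a single-valued map with the same stress tensor, and collect the basic properties of such maps.

\subsection{Known results}
Testing $\Div T(u)=0$ with radial fields gives the monotonicity formula
\begin{equation}\label{eq:mon}
\Theta(B_R(y))-\Theta(B_r(y))=2\int_{B_R(y)\setminus B_r(y)}\frac{|Du(x)(x-y)|^2}{|x-y|^m}\,dx .
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{Lee}}]\label{thm:lee}
Let $f=(f^b)_b$ be a finite family of weakly stationary maps $f^b\in W^{1,2}(B_1,\mathcal A_{Q_b}(\R^n))$ with $\Div\sum_bT(f^b)=0$. Then $[f]_{C^{0,\alpha_0}(B_{1/2})}\le C\|f\|_{L^2(B_1)}$, where $\alpha_0,C>0$ depend only on $m$, $n$ and $\sum_bQ_b$.
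\end{theorem}

This is stated in \cite{Lee} for $m\ge3$. The case $m=2$ follows by adding a dummy variable.

\subsection{Ordered maps}
Put $N=nQ$ and divide the coordinates of $\R^N$ into $n$ consecutive blocks of length $Q$. Let $\cK=\{1\le k<N: Q\nmid k\}$ and $\bn_k=e_{k+1}-e_k$. For $k\in\cK$ we call $u\cdot\bn_k$ the $k$-th \emph{gap} of $u$. We denote by $p_k$ the sum of the entries $u_j$ with $j>k$ in the block of $k$.

\begin{definition}
The class $\cS(\Omega)$ consists of the continuous maps $u\in W^{1,2}_\loc(\Omega,\R^N)$ such that $\Div T(u)=0$ and
\[
\Delta u=\sum_{k\in\cK}\bn_k\,\nu_k ,
\]
where each $\nu_k$ is a nonnegative Radon measure supported in the set where the $k$-th gap attains its infimum over $\Omega$. An index $k$ is \emph{active} if $\nu_k\ne0$.
\end{definition}

Note that $\nu_k=\Delta p_k$. The class is preserved by restriction, by rescaling and by adding constants.

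\begin{lemma}[cf.\ {\cite[Section 2]{Lee}}]\label{lem:sort}
Let $f$ be stationary, and let the $l$-th block of $u$ list the numbers $f_i\cdot e_l$ in nondecreasing order. Then $u\in\cS(\Omega)$ and $|Du|=|Df|$.
\end{lemma}

\begin{proof}
The map $u$ is continuous by Theorem \ref{thm:lee}. Using absolutely continuous selections on lines and polarizing, we get $Du^TDu=\sum_iDf_i^TDf_i$ a.e. Thus $T(u)=T(f)$.

Consider the first block, and set $p_0=u_1+\dots+u_Q$ and $p_Q=0$. Test \eqref{eq:outer} with $\zeta(x)\theta(y_1)e_1$, where $\theta$ is constant or a smoothed step inside a gap. This shows that $p_0$ is harmonic, and that $p_k$ is harmonic where the $k$-th gap is positive. Suppose that this gap vanishes at $x_0$. Let $a<k<b$ be the nearest indices that equal $0$ or $Q$, or have a positive gap at $x_0$. Since $j\mapsto p_j$ is concave, $(b-a)p_k\ge(b-k)p_a+(k-a)p_b$. Equality holds at $x_0$, and the right side is harmonic near $x_0$. Hence $p_k$ is subharmonic. The other blocks are treated in the same way.
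\end{proof}

It therefore suffices to prove energy decay and integrability estimates in $\cS$. Indeed, Morrey's lemma, applied to the scalar functions $\G(f(\cdot),S)$ with $S\in\Iq(\R^n)$, turns a bound $\Theta(B_r(x))\le M^2r^{2\alpha}$ into $[f]_{C^{0,\alpha}}\le C(m)M/\alpha$.

The next lemma is the only source of the factor $nQ^3$.

\begin{lemma}\label{lem:mass}
If $u\in\cS(B_2)$, then $|\Delta u|(B_1)\le\sqrt2\sum_k\nu_k(B_1)\le C(m)\sqrt{nQ^3}\,\big(\Theta(B_2)-\Theta(B_1)\big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(B_2)$ be a radial cutoff equal to $1$ on $B_1$. Then $\nu_k(B_1)\le-\int\partial_r\eta\,\partial_rp_k$, and $\sum_k|\partial_rp_k|\le Q\sum_j|\partial_ru_j|\le Q\sqrt N\,|\partial_ru|$. Now apply Cauchy--Schwarz and \eqref{eq:mon}.
\end{proof}

Let $u\in\cS(B)$, and let $P$ be the orthogonal projection onto the span of the $\bn_k$ with $k$ active. The \emph{reduction} of $u$ on $B$ is $u^\flat=Pu-c$, where the constant $c$ in the range of $P$ is chosen so that every active gap has minimum zero. Then $u-u^\flat$ is harmonic and $T(u)=T(u^\flat)+T(u-u^\flat)$. Consequently
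\[
u^\flat\in\cS(B),\qquad u^\flat\cdot\Delta u^\flat=0 .
\]
Moreover, $u^\flat$ vanishes exactly where all its active gaps vanish.

\subsection{Compactness and cones}

\begin{lemma}\label{lem:comp}
There are $\alpha_0,L>0$, depending on $m,n,Q$, such that
\[
[u]_{C^{0,\alpha_0}(B_{1/2})}\le L\|Du\|_{L^2(B_1)}\qquad\forall u\in\cS(B_1).
\]
If $u_i\in\cS(B_1)$ have locally bounded energy and $u_i(0)$ is bounded, then a subsequence converges locally uniformly and strongly in $W^{1,2}_\loc$ to a map in $\cS(B_1)$.
\end{lemma}

\begin{proof}
By covering, it is enough to prove the estimate on $B_{2^{-1-l}}$ for maps with at most $l$ active indices. We argue by induction on $l$; for $l=0$ the map is harmonic. We may assume that $u=u^\flat$ and $\|Du\|_{L^2}=1$.

Each maximal string of entries linked by active indices is an ordered list, and so defines a scalar multivalued map. This map is weakly stationary, because
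\[
\sum_j\int Du_j\cdot D[\psi(x,u_j)]=-\sum_k\int\big(\psi(x,u_{k+1})-\psi(x,u_k)\big)\,d\nu_k=0 ,
\]
where the sums run over the string. Theorem \ref{thm:lee} gives $[u]_{C^{0,\alpha_0}(B_{1/2})}\le C\|u\|_{L^2}$, and we are done unless $\|u\|_{L^2}$ is large. In that case the same bound and Poincar\'e's inequality show that $u/\|u\|_{L^2}$ is uniformly close on $B_{1/2}$ to its mean. The mean lies in the range of $P$ and has length comparable to $1$. Hence some active gap has no zero in $B_{1/2}$, and the inductive hypothesis applies there.

For the second claim, let $u$ be a locally uniform limit. The measures $\nu_k^i$ are locally bounded by Lemma \ref{lem:mass}. Testing $\Delta(u_i-u)$ with a cutoff times $u_i-u$ gives strong convergence. Every point of $\spt\nu_k$ is a limit of points of $\spt\nu_k^i$, so it minimizes the limiting gap.
\end{proof}

A \emph{cone} is a nonzero map $u\in\cS(\R^m)$ that is homogeneous of positive degree and satisfies $u\cdot\Delta u=0$.

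\begin{lemma}\label{lem:freq}
Let $0\not\equiv u\in\cS(B_1)$ satisfy $u\cdot\Delta u=0$. Then $H(r)=r^{1-m}\int_{\partial B_r}|u|^2$ is positive, $rH'(r)=2\Theta(B_r)$, and the frequency $I(r)=\Theta(B_r)/H(r)$ is nondecreasing. If $u(0)=0$ and $\beta=I(0^+)$, then $\Theta(B_r)=O(r^{2\beta})$, and for any $r_i\downarrow0$ a subsequence of $u(r_i\,\cdot)/\sqrt{H(r_i)}$ converges to a cone of degree $\beta$.
\end{lemma}

\begin{proof}
This is Almgren's argument \cite[Theorems 3.15 and 3.19]{DS}. It uses only \eqref{eq:mon}, the identity $\int_{B_r}|Du|^2=\int_{\partial B_r}u\cdot\partial_ru$, and the compactness given by Lemma \ref{lem:comp}.
\end{proof}

Let $u\in\cS(\Omega)$ and $x\in\spt\Delta u$. On a small ball around $x$ the set of active indices is $J(x)=\{k:x\in\spt\nu_k\}$, and the reduction vanishes at $x$. Let $\beta(x)$ be its limiting frequency at $x$. It is the degree of a cone, and
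\begin{equation}\label{eq:point}
\Theta(B_r(x))=O\big(r^{2\min\{\beta(x),1\}}\big)\qquad\text{as }r\downarrow0 .
\end{equation}

\section{Energy and flux: proof of Theorem \ref{thm:flux}}\label{sec:flux}

We argue by contradiction. Steps 1 and 2 select a ball at which to blow up. Steps 3 and 4 produce a nonconstant harmonic map outside a plane of codimension two. Steps 5 and 6 show that this map is constant. We write $\mu=|Du|^2dx$, $\nu=|\Delta u|$ and $g=Du^TDu\,dx$. No constant in this section depends on $N$.

Suppose that admissible maps $u_i$, with values in $\R^{N_i}$, have finite optimal constants $K_i\to\infty$ in \eqref{eq:HK}. We drop the index $i$ and pass to subsequences freely. Choose a ball on which \eqref{eq:HK} fails with $K/2$, and normalize so that it is $B_1$ and $\mu(B_1)=1$. Then
\begin{equation}\label{eq:norm}
\nu(B_2)\le C(m)K^{-1/2},\qquad\int_{B_2}|Du|\le C(m)A^{-1/2}.
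\end{equation}
By \eqref{eq:HK} and a covering, $\mu(B_{7/4})\le C$. Hence, by \eqref{eq:mon},
\begin{equation}\label{eq:morrey}
\Theta(B_r(y))\le C\qquad\text{for }y\in B_{3/2},\ r\le\tfrac14 .
\end{equation}

\medskip\noindent\emph{Step 1: a Whitney covering.}
Write $u=h+w$, where $w$ is the Newtonian potential of $\Delta u\res B_2$. Then $\|Dw\|_{L^1(B_2)}\to0$, and $|Dh|\le C(m)A^{-1/2}+o(1)$ on $B_{3/2}$. Let $E$ be the open set where the maximal function of $\mathbf 1_{B_2}|Dw|$ exceeds $1$. We have $|E|\to0$ and $\int_{B_1\setminus E}|Dw|^2\to0$. If $A_0(m)$ is large, it follows that $\mu(B_1\cap E)\ge3/4$.

Let $\kappa>0$ be a small constant. Call a ball as in \eqref{eq:morrey} \emph{heavy} if $\Theta\ge\kappa$ on it, and put
\[
\varrho(x)=\inf\{r+|x-y|: B_r(y)\text{ heavy}\},\qquad \ell(x)=\min\{\varrho(x),\dist(x,E^c)\}.
\]
The function $\ell$ is $1$-Lipschitz, and $\varrho>0$ at Lebesgue points of $|Du|^2$. Cover $B_1\cap\{\ell>0\}$ by balls $W=B_{r_W}(x_W)$ with $x_W\in B_1$ and dyadic radii $r_W\in(\ell(x_W)/40,\ell(x_W)/20]$, such that the balls $\frac15W$ are disjoint. The balls $2W\subset E$ have bounded overlap. Moreover $\sup r_W\to0$, $\sum\mu(W)\ge3/4$, and no $W$ is heavy. We discard three families, in this order.

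(a) \emph{Balls with $\Theta(W)\le2KF(2W)^2$.} They satisfy $\Theta(W)\le\sqrt{2K\Theta(W)}\,F(2W)$. Their total energy is thus at most $C\sqrt{\kappa K}\,\nu(B_2)\le C\sqrt\kappa$. We fix $\kappa$ so that this is at most $1/4$. By \eqref{eq:HK}, all other balls satisfy
\begin{equation}\label{eq:Gdom}
\Theta(W)\le2A\,G(2W)^2 .
\end{equation}

(b) \emph{Balls with $\ell(x_W)=\dist(x_W,E^c)$.} Here $\fint_{2W}|Du|\le C$. By \eqref{eq:Gdom} their total energy is at most $CA|E|\to0$.

(c) \emph{Balls with $F(B_r(x_W))>K^{-1/4}$ for some $r\in[r_W,\frac1{20}]$.} By Vitali's lemma and \eqref{eq:morrey}, their total energy is at most $CK^{1/4}\nu(B_2)\to0$.

Call the remaining balls \emph{good}. Their total energy is at least $1/4$, and they satisfy $20r_W\le\varrho(x_W)<40r_W$. Estimating the potential on dyadic annuli around $x_W$ gives $G(2W)\le C(r_W+K^{-1/4})$. By \eqref{eq:Gdom}, $\Theta(W)\to0$ uniformly over the good balls.

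\medskip\noindent\emph{Step 2: selection of a ball.}
For dyadic $s\le1/8$ define a measure on $B_{3/2}$ by
\[
\sigma_s=\mathbf 1_{\{s\le\varrho<2s\}}\big(\mu+\sqrt K\nu\big)+\big[\Theta(B_{2s}(\cdot))-\Theta(B_s(\cdot))\big]\mu ,
\]
and set $\sigma_s=0$ for larger $s$. By \eqref{eq:norm} and \eqref{eq:morrey}, $\sum_s\sigma_s(B_{3/2})\le C$.

Each good ball has a heavy ball nearby, so $\mu(90W)\ge\kappa r_W^{m-2}$ by monotonicity. In view of \eqref{eq:morrey}, at most $C2^{j(m-2)}$ good balls of a given radius $r$ have their centers within distance $2^jr$ of a given point. Therefore
\[
\sum_{W\text{ good}}\ \sum_{j,k\ge0}2^{-j(m-2)-(j+k)/2}\,\sigma_{2^{j-k}r_W}(2^jW)\le C .
\]
Choose a good $W$ with $\mu(W)>0$ for which the inner sum is at most $C\mu(W)$. Set
\[
\Lambda=\Theta(W)^{-1}\to\infty,\qquad v(x)=\Lambda^{1/2}\,u(x_W+r_Wx).
\]
From now on $\mu,\nu,g,T,\Theta$ refer to $v$, and $\varrho$ is rescaled accordingly. The map $v$ still satisfies \eqref{eq:HK}. We have $\mu(B_1)=1$ and $20\le\varrho(0)<40$. For dyadic $R\in[1,1/(8r_W)]$ and $s\le R$, we have $\mu(B_R)\le C\Lambda R^{m-2}$ and
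\begin{gather}
\big(\mu+\sqrt{\Lambda K}\,\nu\big)\big(B_R\cap\{s\le\varrho<2s\}\big)\le CR^{m-1}s^{-1/2},\label{eq:layer}\\
\int_{B_R}\big[\Theta(B_{2s}(y))-\Theta(B_s(y))\big]\,d\mu(y)\le C\Lambda R^{m-1}s^{-1/2}.\notag
\end{gather}
Using \eqref{eq:mon} and summing over smaller scales, the last inequality gives
\begin{equation}\label{eq:pinch}
\int_{B_R}\int_{B_s(y)}|Dv(x)(x-y)|^2\,dx\,d\mu(y)\le C_R\,\Lambda\,s^{m-1/2},\qquad 0<s\le R .
\end{equation}

\medskip\noindent\emph{Step 3: concentration on a plane.}
Let $M,\bar g,\bar T$ be the weak limits of $\mu/\Lambda$, $g/\Lambda$, $T/\Lambda$. The heavy ball near $W$ shows that $M\neq0$. Divide \eqref{eq:pinch} by $\Lambda^2$ and pass to the limit. This gives $\bar g(dx)(x-y)=0$ for every $y\in\spt M$. Hence $\bar g$ annihilates every direction $e$ parallel to the affine hull $V$ of $\spt M$. For such $e$, the equation $\Div\bar T=0$ reads $\partial_eM=0$. So $M$ is a multiple of Lebesgue measure on $V$.

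Testing $\Div\bar T=0$ with radial fields centered on $V$ gives $\dim V=m-2$. Testing it with normal fields that vanish on $V$ shows that the normal block of $\bar T$ is zero. After multiplying $\Lambda$ by a constant, we thus have
\begin{equation}\label{eq:plane}
M=\mathcal H^{m-2}\res V,\qquad\bar g=\tfrac12\,P_{V^\perp}M .
\end{equation}

Let $\varrho_\infty$ be the locally uniform limit of $\varrho$. By \eqref{eq:layer}, $\mu$ is locally bounded on $\{\varrho_\infty>0\}$, so $\varrho_\infty=0$ on $V$. If heavy balls converge to a ball with center $y$ and radius $r\ge0$, monotonicity gives $M(\overline B_{r'}(y))>0$ for all $r'>r$. These two facts imply $\varrho_\infty=\dist(\cdot,V)$. In particular $\dist(B_1,V)\ge19$.

\medskip\noindent\emph{Step 4: strong convergence away from the plane.}
Let $B$ be a ball with $4B\cap V=\emptyset$. By \eqref{eq:layer}, $\mu(2B)$ is bounded and $\sqrt K\nu(2B)\to0$. Repeat Step 1 for $v=h+w$ on $2B$, now with $\ell=\dist(\cdot,E^c)$. By monotonicity $\Theta$ is bounded on the Whitney balls. So those of type (a) have total energy at most $C\sqrt K\nu(2B)\to0$. All the others are of type (b). Hence $\mu(B\cap E)\to0$, and $\|Dv-Dh\|_{L^2(B)}\to0$.

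Take a dense sequence $\zeta_l\in C_c^\infty(\R^m\setminus V,\R^m)$. Embed $\R^{N_i}$ isometrically in $\ell^2$ so that $\int Dv\,\zeta_l$ lies in the span of $e_1,\dots,e_l$ for every $l$. Along a subsequence all these vectors converge. Since the maps $Dh$ are locally bounded and equi-Lipschitz, $Dv\to Dv_\infty$ strongly in $L^2_\loc(\R^m\setminus V)$, where $v_\infty\colon\R^m\setminus V\to\ell^2$ is harmonic. It is not constant, because $\mu(B_1)=1$.

Choose new coordinates $x=(x',x'')\in\R^2\times\R^{m-2}$ with $V=\{x'=0\}$, and put $\rho=|x'|$. By \eqref{eq:layer} and Cauchy--Schwarz, for $R\ge1$,
\begin{equation}\label{eq:growth}
\int_{B_R\cap\{s<\rho<2s\}}|Dv_\infty|^2\le CR^{m-1}s^{-1/2},\qquad\int_{B_R}|Dv_\infty|\le CR^{m-3/4}.
\end{equation}
As $V$ has codimension two, the components of $v_\infty$ belong to $W^{1,1}_\loc(\R^m)$.

Let $v_1$ be $v_\infty$ minus its average under rotations of $x'$. To compute $\Delta v_1$ it suffices to use test functions with zero average under these rotations. They are $O(\rho)$, so cutting them off near $V$ produces an error that tends to zero. Thus $v_1$ is harmonic in $\R^m$, and $Dv_1=0$ by \eqref{eq:growth} and the mean value property. Hence $v_\infty$ depends only on $(\rho,x'')$.

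\medskip\noindent\emph{Step 5: the height of the concentrated energy.}
We use indices $a,b$ for $x'$ and $j$ for $x''$, with the summation convention. Fix $0\le\psi\in C_c^\infty(\R^{m-2})$, and choose $R$ with $\{\rho\le2,\ x''\in\spt\psi\}\subset B_{R/4}$. Constants may now depend on $\psi$. If a bounded set $U$ has $\mu$-barycenter $y_U$, then
\begin{equation}\label{eq:cov}
\int_U g(U)[y-y_U,y-y_U]\,d\mu(y)\le\int_U\int_U|Dv(x)(x-y)|^2\,dx\,d\mu(y).
\end{equation}

Take first $U=B_R$, and let $\Sigma$ be the covariance matrix of the normalized measure $\mu\res U$. By \eqref{eq:pinch}, $\operatorname{tr}(\Sigma\,g(U))\le C$. By \eqref{eq:plane}, the $m-2$ largest eigenvalues of $\Sigma$ are bounded below, and the span of their eigenvectors converges to $V$. Moreover $g(U)\ge c\Lambda$ on the other two eigenvectors. After rigid motions that tend to the identity, we therefore have
\begin{equation}\label{eq:height}
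\int_{B_{R/2}}|D''v|^2+|x'|^2|Dv|^2\le C ,
\end{equation}
where $D''$ is the derivative in $x''$. By Cauchy--Schwarz and \eqref{eq:plane}, there are $\xi_a,Y_{aj}\in L^2(M)$ such that
\[
\Lambda^{-1/2}x_a\,\mu\rightharpoonup\xi_aM,\qquad\Lambda^{-1/2}T_{aj}\rightharpoonup Y_{aj}M\qquad\text{in }B_{R/2}.
\]
For the same reason, the limits of the total variations are absolutely continuous with respect to $M$.

Let $\chi(x')$ be a cutoff in the unit disc, equal to $1$ near $0$, and let $\zeta(x'')$ be smooth and supported in $\{|x''|<R/3\}$. Test $\Div T=0$ with $\chi\zeta e_a$ and with $x_a\chi\zeta e_j$. The terms containing $D\chi$, and those quadratic in $D''v$, stay bounded. Hence
\[
\int\chi\,T_{aj}\partial_j\zeta=O(1),\qquad\int\chi\big(\zeta\,T_{aj}+x_a|Dv|^2\partial_j\zeta\big)=O(1).
\]
Dividing by $\Lambda^{1/2}$, we get $\partial_jY_{aj}=0$ and $Y_{aj}=\partial_j\xi_a$. So $\xi$ is harmonic in $\{|x''|<R/3\}$.

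Next fix a small $\delta>0$. Tile $V$ by cubes $q$ of side $\delta$, keep those that meet $\spt\psi$, and let $U_q=\{\rho<\delta,\ x''\in q\}$. For large $i$, \eqref{eq:plane} gives $\mu(U_q)\le2\Lambda\delta^{m-2}$ and
\[
g(U_q)[z,z]\ge c\Lambda\delta^{m-2}|z'|^2-|z''|^2\int_{U_q}|D''v|^2 .
\]
Sum \eqref{eq:cov} over $q$, and use \eqref{eq:pinch} with $s=C\delta$ together with \eqref{eq:height}. We obtain
\[
\sum_q\int_{U_q}|y'-y_{U_q}'|^2\,d\mu(y)\le C\delta^{3/2}.
\]
Since $\Lambda^{1/2}y'_{U_q}\to\fint_q\xi$ and $\xi$ is smooth, it follows that
\begin{equation}\label{eq:graph}
\limsup_{i\to\infty}\int_{\{\rho<\delta,\ x''\in\spt\psi\}}\big|x'-\Lambda^{-1/2}\xi(x'')\big|^2\,d\mu\le C\delta^{3/2},
\end{equation}
with $C$ independent of $\delta$.

\medskip\noindent\emph{Step 6: the normal dilation.}
Let $\phi=\phi_0(\rho/\delta)$, where $\phi_0$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $X=\phi\,\psi(x'')\,(x',0)$ we have
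\[
T:DX=2\phi\psi|D''v|^2+\psi\,\rho\,\partial_\rho\phi\;T_{\rho\rho}+\phi\,x_aT_{aj}\partial_j\psi .
\]
Consider the tube $\{\rho<\delta\}$, where the middle term vanishes. By \eqref{eq:height} and \eqref{eq:graph}, replacing $x_a$ with $\Lambda^{-1/2}\xi_a$ changes the integral of the last term by at most $C\delta^{3/4}+o(1)$. After this replacement the integral converges to
\[
\int_V\xi_a\,\partial_j\xi_a\,\partial_j\psi=-\int_V\psi|D\xi|^2 .
\]
For the first term, expand $\int_{\{\rho<\delta\}}\psi\sum_j|\partial_jv+\Lambda^{-1/2}\partial_j\xi_a\,\partial_av|^2\ge0$. Using $2\partial_av\cdot\partial_jv=-T_{aj}$ and \eqref{eq:plane}, we find
\[
\liminf_{i\to\infty}\int_{\{\rho<\delta\}}2\psi|D''v|^2\ge\int_V\psi|D\xi|^2 .
\]
So in the limit the tube contributes at least $-C\delta^{3/4}$ to $\int T:DX=0$. By Step 4,
\[
\int_{\{\delta<\rho<2\delta\}}T(v_\infty):DX\le C\delta^{3/4}.
\]
By the rotational symmetry, $T_{\rho\rho}(v_\infty)=|D''v_\infty|^2-|\partial_\rho v_\infty|^2$. Also $D''v_\infty\in L^2(B_{R/2})$ by \eqref{eq:height}, and the term containing $\partial_j\psi$ is $O(\delta^{1/2})$ by \eqref{eq:growth}. Hence
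\[
\lim_{\delta\to0}\int\psi\,\rho\,|\partial_\rho\phi|\,|\partial_\rho v_\infty|^2=0 .
\]
This holds for every $\psi$, and $\int_{\R^2}|\partial_\rho\phi|\rho^{-1}dx'=2\pi$. Given $\zeta\in C_c^\infty(\R^m)$, test $\Delta v_\infty=0$ with $(1-\phi)\zeta$. By Cauchy--Schwarz,
\[
\int Dv_\infty D\zeta=\lim_{\delta\to0}\int\zeta\,\partial_\rho\phi\,\partial_\rho v_\infty=0 .
\]
Thus $v_\infty$ is harmonic in $\R^m$, and it is constant by \eqref{eq:growth}. This contradicts Step 4.\qed

\section{Polynomial exponent: proof of Theorem \ref{thm:poly}}

We first check the hypothesis of Theorem \ref{thm:flux}, and then conclude by hole filling. By adding a dummy variable we may assume $m\ge3$.

\begin{lemma}\label{lem:finite}
Every $u\in\cS(\Omega)$ satisfies \eqref{eq:HK} with some $A=A(m)$ and some $K=K(m,n,Q)$.
\end{lemma}

\begin{proof}
Let $B=B_1$, $F=F(B_2)$ and $G=G(B_2)$. Write $u=h+w$ as in Step 1 above. With $C=C(m)$,
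\[
\|w\|_{W^{1,1}(B_2)}\le CF,\qquad\sup_{B_{3/2}}|Dh|\le C(F+G).
\]
Let $1\le t<t'\le3/2$ and $B'=B_{(t+t')/2}$. Applying Lemma \ref{lem:comp} on a chain of small balls gives $\osc_{B'}u\le CL(t'-t)^{-m}\mu(B_{t'})^{1/2}$. Moreover $\|w\|_{L^\infty(B')}\le\osc_{B'}u+C(F+G)$. Testing $\Delta w$ with $w$ times a cutoff in $B'$, we get
\[
\int_{B_t}|Dw|^2\le C(t'-t)^{-1}\,\|w\|_{L^\infty(B')}\,F .
\]
By Young's inequality,
\[
\mu(B_t)\le\tfrac12\mu(B_{t'})+C(1+L^2)(t'-t)^{-2m-2}F^2+CG^2 .
\]
The iteration lemma \cite[Lemma 6.1]{Giu} gives $\mu(B_1)\le C(1+L^2)F^2+CG^2$ with $C=C(m)$.
\end{proof}

We may enlarge $A$. By Theorem \ref{thm:flux}, every map in $\cS$ then satisfies \eqref{eq:HK} with $K$ and $A$ depending only on $m$.

Let $u\in\cS(B_2)$ and $\theta\le1/8$. Splitting $u$ on $B_1$ into a harmonic map and a potential gives
\[
G(B_{2\theta})\le C\theta\,\Theta(B_1)^{1/2}+C\theta^{1-m}|\Delta u|(B_1).
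\]
Fix a small $\theta=\theta(m)$. By \eqref{eq:HK}, Lemma \ref{lem:mass} and monotonicity,
\[
\Theta(B_\theta)\le\tfrac12\Theta(B_2)+C|\Delta u|(B_1)^2\le\tfrac12\Theta(B_2)+CnQ^3\big(\Theta(B_2)-\Theta(B_\theta)\big).
\]
Therefore $\Theta(B_\theta)\le\big(1-\frac{1}{2+2CnQ^3}\big)\Theta(B_2)$. Iterating, we obtain for all maps in $\cS(B_R(x))$
\begin{equation}\label{eq:decay}
\Theta(B_r(x))\le C(m)\,(r/R)^{2c(m)/(nQ^3)}\,\Theta(B_R(x)),\qquad r\le R .
\end{equation}
Lemma \ref{lem:sort} and Morrey's lemma conclude the proof.\qed

\section{The planar case: proof of Theorem \ref{thm:2d}}

In this section $m=2$ and $\alpha=1/Q$, and constants may depend on $n$ and $Q$. We first derive an inequality for the radial distributions of the measures $\nu_k$. We then deduce the H\"older estimate and the integrability.

\subsection{The inner variation as a double integral}
For a smooth vector field $X$ put
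\[
k_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
\]
Let $u\in\cS(B_2)$ and $\sigma=\Delta u\res B_1$. Write $u=h+\frac1{2\pi}\log|\cdot|*\sigma$ on $B_1$. For $X\in C_c^\infty(B_1,\R^2)$,
\begin{equation}\label{eq:double}
0=\int T(u):DX=\frac1{2\pi}\iint k_X\,d\sigma\cdot d\sigma+2\int\partial_Xh\cdot d\sigma .
\end{equation}
For smooth maps the second equality follows by symmetrizing $\int T(u):DX=2\int\partial_Xu\cdot\Delta u$. In general it follows by mollification: $k_X$ is bounded and continuous off the diagonal, and $\nu_k$ has no atoms because $p_k$ is continuous.

Fix a smooth even function $\chi$, supported in $(-\frac12,\frac12)$, equal to $1$ near $0$ and nonincreasing on $[0,\infty)$. Put $\vartheta(r)=r\chi(r)$ and
\[
\kappa_\pm(\tau,\tau')=\frac{\vartheta(e^\tau)\mp\vartheta(e^{\tau'})}{e^\tau\mp e^{\tau'}},\qquad \mathsf K=2\kappa_+\Id-\kappa_-\mathsf A .
\]
Here $\mathsf A=2\,\Id-(\bn_k\cdot\bn_l)_{k,l\in\cK}$ is the adjacency matrix of $n$ disjoint paths with $Q-1$ vertices each. Its largest eigenvalue is $2\cos\pi\alpha$. Let $\hat\nu=(\hat\nu_k)_k$ be the images of the measures $\nu_k\res B_1$ under $x\mapsto\log|x|$.

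\begin{lemma}\label{lem:rays}
If $u\in\cS(B_2)$ and $\Theta(B_2)\le1$, then for every $s\le0$
\begin{equation}\label{eq:rays}
\iint d\hat\nu(t)\cdot\mathsf K(t-s,t'-s)\,d\hat\nu(t')\le Ce^s\,\Theta(B_{e^s})^{1/2}.
\end{equation}
Moreover, there is a smooth positive function $c_0$ on $(0,1)$ such that
\begin{equation}\label{eq:mellin}
\iint e^{\beta(\tau+\tau')}\,\mathsf K(\tau,\tau')\,d\tau\,d\tau'=c_0(\beta)\big(2\cos(\pi\beta)\Id-\mathsf A\big),\qquad0<\beta<1 .
\end{equation}
\end{lemma}

\begin{proof}
Use $X=\phi(|x|)x$ in \eqref{eq:double}, with $\phi(r)=\chi(e^{-s}r)$. For $|x|=r$ and $|y|=r'$,
\[
k_X(x,y)=\frac{\phi(r)+\phi(r')}2+\frac{(\phi(r)-\phi(r'))(r^2-r'^2)}{2|x-y|^2}.
\]
The second numerator is nonpositive, and $|r-r'|\le|x-y|\le r+r'$. Hence $\kappa_+\le k_X\le\kappa_-$, where $\kappa_\pm$ are evaluated at $(\log r-s,\log r'-s)$. Use the lower bound for the terms $\nu_k\otimes\nu_k$ and the upper bound for the terms $\nu_k\otimes\nu_{k\pm1}$. The term containing $h$ is at most $Ce^s|\Delta u|(B_{e^s/2})$ in absolute value, so Lemma \ref{lem:mass} gives \eqref{eq:rays}.

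Formula \eqref{eq:mellin}, with $c_0(\beta)=\frac{2\pi}{\sin\pi\beta}\int_0^\infty\vartheta(r)r^{2\beta-2}dr$, follows from
\[
\mathrm{p.v.}\!\int_0^\infty\frac{x^{\beta-1}}{1-x}\,dx=\pi\cot\pi\beta,\qquad\int_0^\infty\frac{x^{\beta-1}}{1+x}\,dx=\frac\pi{\sin\pi\beta}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:cone2}
Every planar cone has degree at least $1/Q$.
\end{corollary}

\begin{proof}
A cone of degree $\beta<1$ is not harmonic, so $d\hat\nu=b\,e^{\beta t}dt$ on $\{t<0\}$ for a vector $b\neq0$. Divide \eqref{eq:rays} by $e^{2\beta s}$ and let $s\to-\infty$. By \eqref{eq:mellin}, $2\cos(\pi\beta)|b|^2\le b\cdot\mathsf Ab\le2\cos(\pi\alpha)|b|^2$.
\end{proof}

\subsection{The endpoint exponent}
The H\"older estimate in Theorem \ref{thm:2d} follows from the next proposition.

\begin{proposition}\label{prop:end}
If $u\in\cS(B_2)$ and $\Theta(B_2)\le1$, then $\Theta(B_r)\le Cr^{2/Q}$ for $r\le1$.
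\end{proposition}

\begin{proof}
We argue by induction on the number of active indices, the harmonic case being clear. We may assume $u=u^\flat\not\equiv0$. Let $\eta\in(0,\alpha/2)$ be a small constant, and let
\[
r_1=\inf\big(\{r\le1:I(r)>\alpha-\eta\}\cup\{1\}\big).
\]

\noindent\emph{Step 1: small radii.} If $r_1>0$, then $I(r_1)\le\alpha-\eta$. We claim that fewer indices are active on $B_{cr_1}$, for some $c=c(n,Q,\eta)>0$. Otherwise, rescaling to $r_1=H(r_1)=1$ and using Lemma \ref{lem:comp}, we find a limit map with frequency at most $\alpha-\eta$. It is nonzero, because the frequency bound gives $H(1/2)\ge2^{-2\alpha}$. It vanishes at $0$, because all the active gaps do. This contradicts Lemma \ref{lem:freq} and Corollary \ref{cor:cone2}.

By induction, $\Theta(B_r)\le C(r/r_1)^{2\alpha}\Theta(B_{r_1})$ for $r\le r_1$. Also $\Theta(B_r)\le CH(2r)$. So we may assume $r_1<1$, which gives $H(1)\le2Q$, and it remains to prove
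\begin{equation}\label{eq:goal}
H(r)\le Cr^{2\alpha}\qquad\text{for }r_1<r\le1 .
\end{equation}

\noindent\emph{Step 2: logarithmic variables.} For $t\le0$ put
\[
\mathsf h(t)=e^{-2\alpha t}H(e^t),\qquad\mathsf w(t)=(I(e^t)-\alpha)\mathsf h(t),\qquad y_k(t)=e^{-\alpha t}\int_{S^1}p_k(e^t\theta)\,d\theta .
\]
The identities behind Lemma \ref{lem:freq} give $\mathsf h'=2\mathsf w$ and the Weiss formula
\begin{equation}\label{eq:weiss}
\mathsf w'=2\int_{S^1}\big|\partial_t\big(e^{-\alpha t}u(e^t\theta)\big)\big|^2d\theta\ge c\,|y'|^2 .
\end{equation}
Continue $e^{\alpha t}y$ affinely to $t>0$. Then $(e^{\alpha t}y)''=\hat\nu$ on $\R$, and $|y(0)|^2+\int_0^\infty|y'|^2\le C$.

Fix $t_0<0$. If $I(e^{t_0})\ge\alpha$, then $\mathsf h(t_0)\le\mathsf h(0)\le C$. So assume $I(e^{t_0})<\alpha$. Since $u$ is reduced, each string of linked entries is ordered and has sum zero. Hence the subharmonic functions $p_k$ are nonnegative, and $u=\sum_kp_k\bn_k$. Poisson's formula then gives
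\begin{equation}\label{eq:hy}
\mathsf h(t_0)\le\mathsf h(t_0-1)\le C|y(t_0)|^2 .
\end{equation}

Let $\omega(t)=\min\{1,e^{(1+\alpha/2)(t-t_0)}\}$ and $D=\int_\R\omega|y'|^2$. Since $H$ is nondecreasing and $\alpha\le1/2$, we have $\omega(t)\mathsf h(t)\le e^{(t-t_0)/4}\mathsf h(t_0)$ for $t\le t_0$. Moreover $\alpha-I\le\alpha$ everywhere, and $\alpha-I\le\eta$ above $r_1$. Integrating \eqref{eq:weiss} by parts gives
\begin{equation}\label{eq:D}
D\le C-C\int_{-\infty}^{t_0}\omega'\,\mathsf w\,dt\le C+C\big(\eta+(r_1e^{-t_0})^{1/4}\big)\mathsf h(t_0).
\end{equation}
In Step 3 we show that
\begin{equation}\label{eq:yD}
|y(t_0)|^2\le C(1+D).
\end{equation}
The constants in \eqref{eq:hy}--\eqref{eq:yD} do not depend on $\eta$. For small $\eta$ these inequalities give $\mathsf h(t_0)\le C$ whenever $e^{t_0}\ge Cr_1$. Since $H$ is nondecreasing, \eqref{eq:goal} follows.

\smallskip\noindent\emph{Step 3: proof of \eqref{eq:yD}.}
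Let $Z=e^{\alpha(\tau+\tau')}\partial_\tau^2\partial_{\tau'}^2\mathsf K$. The functions $\kappa_\pm$ are divided differences of the odd function $\vartheta\in C_c^\infty(\R)$. Therefore
\[
|Z(\tau,\tau')|\le Cz(\tau)z(\tau'),\qquad z(\tau)=e^{\alpha\tau-|\tau|}.
\]
Integrate by parts twice in each variable in \eqref{eq:rays}. There are no boundary terms: as $t\to-\infty$ the function $e^{\alpha t}y$ is bounded and its derivative tends to zero, and as $t\to+\infty$ it grows at most linearly. Multiply by $e^{-2\alpha s}$ and integrate in $s$. By \eqref{eq:decay} and $2\alpha\le1$,
\begin{equation}\label{eq:Zineq}
\int_{t_0}^0\iint y(s+\tau)\cdot Z(\tau,\tau')\,y(s+\tau')\,d\tau\,d\tau'\,ds\le C .
\end{equation}
All errors below are estimated by Cauchy--Schwarz and the bounds
\[
\int_{t_0-\tau_-}^\infty|y'|^2\le e^{(1+\alpha/2)\tau_-}D,\qquad\int(1+\tau^2)\,e^{(1+\alpha/2)\tau_-}z(\tau)\,d\tau\le C,
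\]
where $\tau_-=\max\{-\tau,0\}$.

The matrix $Z$ is symmetric, and $Z(\tau,\tau')=Z(\tau',\tau)$. Put $Z_1(\tau)=\int Z\,d\tau'$ and $\bar Z=\int Z_1$. Using $2a\cdot Zb=a\cdot Za+b\cdot Zb-(a-b)\cdot Z(a-b)$, the left side of \eqref{eq:Zineq} equals
\[
\int_{t_0}^0y\cdot\bar Zy\,dt-\int\!\!\int_{t_0}^{t_0+\tau}y(t)\cdot Z_1(\tau)y(t)\,dt\,d\tau+\int\!\!\int_0^\tau y(t)\cdot Z_1(\tau)y(t)\,dt\,d\tau+O(D).
\]
The third term is $O(1+D)$. In the second term we replace $y(t)$ by $y_0=y(t_0)$, at a cost $O(D+|y_0|\sqrt D)$.

By \eqref{eq:mellin}, $\iint e^{(\beta-\alpha)(\tau+\tau')}Z=c_1(\beta)(2\cos(\pi\beta)\Id-\mathsf A)$, where $c_1=\beta^4c_0$. Evaluating and differentiating at $\beta=\alpha$, we find
\[
\bar Z\ge0,\qquad-\int\tau Z_1(\tau)\,d\tau=\pi c_1(\alpha)\sin(\pi\alpha)\,\Id-l\bar Z,\qquad l=\frac{c_1'(\alpha)}{2c_1(\alpha)} .
\]
If $t_0\ge-|l|$, then \eqref{eq:yD} is trivial. Otherwise restrict the first term to $[t_0,t_0+|l|]$. It is then at least $|l|\,y_0\cdot\bar Zy_0-C(D+|y_0|\sqrt D)$. Altogether,
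\[
\pi c_1(\alpha)\sin(\pi\alpha)\,|y_0|^2\le C\big(1+D+|y_0|\sqrt D\big),
\]
which proves \eqref{eq:yD}.
\end{proof}

\subsection{Sharp integrability}
Fix $2<p<2Q/(Q-1)$. For a ball $B$ of radius $r$ let $\varpi_u(B)=r^{2-p}\big(\int_{3B}|Du|^2\big)^{p/2}$.

\begin{lemma}\label{lem:cover}
If $u\in\cS(B_3)$, then $\overline B_1\cap\spt\Delta u$ can be covered by finitely many balls of radius at most $1/4$ with $\sum\varpi_u(B)<1/4$.
\end{lemma}

\begin{proof}
Fix a nonempty $J\subset\cK$ and let $S=\{x:J(x)=J\}$. The reduction near a point $x\in S$ vanishes on $S$. Since its blow-ups are nonzero, $S$ has no Lebesgue density point. So $|S|=0$.

A cone of degree $\beta<1$ has an entire Hopf differential that is homogeneous of negative degree, hence zero. Then $\partial_ru\cdot\partial_\theta u=0$ for this cone, so its modulus is constant on $S^1$ and it has no zero there. It follows that the points of $S$ with $\beta(x)<1$ are isolated in $S$, and so are countable. At these points $\varpi_u(B_r(x))=O(r^{2-p+p/Q})\to0$, by \eqref{eq:point} and Corollary \ref{cor:cone2}.

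At the other points $\varpi_u(B_r(x))\le C_xr^2$. These points form a countable union of null sets on each of which $C_x$ is bounded. Thus there are countable covers with arbitrarily small sum, and we take a finite subcover.
\end{proof}

Set $N_s(u,B)=\int_B\big(\fint_{B_s(y)}|Du|^2\big)^{p/2}dy$ and
\[
\Gamma(s)=\sup\big\{N_{s'}(u,B_1): s\le s'\le1,\ u\in\cS(B_3),\ \Theta(B_3)\le1\big\}<\infty .
\]
By Fatou's lemma, it suffices to show that $\Gamma$ is bounded. By scaling,
\begin{equation}\label{eq:scale}
N_s(w,B)\le\Gamma(s)\,\varpi_w(B)\qquad\text{if $w\in\cS(3B)$ and $B$ has radius in $[s,1]$.}
\end{equation}
If $\Gamma$ is unbounded, there are $s_i\to0$ and competitors $u_i$ with $N_{s_i}(u_i,B_1)\ge\Gamma(s_i)/2\to\infty$. By Lemma \ref{lem:comp} we may assume $u_i\to u$. By \eqref{eq:scale}, the balls of Lemma \ref{lem:cover} for $u$ contribute at most $\Gamma(s_i)/4$ to $N_{s_i}(u_i,B_1)$, for large $i$.

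Cover the rest of $\overline B_1$ by finitely many balls $B$ with $4B\subset B_3\setminus\spt\Delta u$. Along a subsequence, the active indices of $u_i$ on each $3B$ do not depend on $i$. For such an index, the gap of $u$ is harmonic in $4B$ and has an interior minimum, so it is constant. Hence the reduction of $u_i$ on $3B$ has energy tending to zero. The rest of $u_i$ is harmonic there, with bounded energy. By \eqref{eq:scale}, $N_{s_i}(u_i,B)\le C_B+o(1)\Gamma(s_i)$.

Adding up gives $\Gamma(s_i)/2\le C+(\frac14+o(1))\Gamma(s_i)$, a contradiction. This completes the proof of Theorem \ref{thm:2d}.\qed

\section{Dimension three: proof of Theorem \ref{thm:3d}}

We bound the degree of cones from below, and then conclude by compactness.

\begin{proposition}\label{prop:cone3}
Every cone on $\R^3$ has degree at least $c/(Q^2\log(nQ))$, where $c>0$ is absolute.
\end{proposition}

\begin{proof}
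All constants in this proof are absolute. Write $u=r^\beta\varphi(\theta)$, and put $\lambda=\beta(\beta+1)$ and $E=\int_{S^2}|\nabla\varphi|^2$. Then
\[
\Delta_{S^2}\varphi+\lambda\varphi=\sum_k\bn_k\tilde\nu_k\quad\text{with }\tilde\nu_k\ge0,\qquad E=\lambda\|\varphi\|_{L^2}^2 .
\]
Let $\sigma_j=\Delta_{S^2}\varphi_j$, $s_j=|\sigma_j|(S^2)$ and $S=\sum_js_j^2$. Since $\tilde\nu_k(S^2)=\lambda\int_{S^2}p_k$ and $\sum_kp_k^2\le Q^2|\varphi|^2$, we have
\begin{equation}\label{eq:S}
S\le C\lambda^2Q^2\|\varphi\|^2_{L^2}=C\lambda Q^2E .
\end{equation}

We use the chordal distance on $S^2$. The measures $|\sigma_j|$ have bounded logarithmic potentials, because the $p_k$ are continuous. Since $\frac1{2\pi}\log|x-y|$ is a Green function on $S^2$,
\begin{equation}\label{eq:green}
2\pi E=\sum_j\iint\log\frac1{|x-y|}\,d\sigma_j\,d\sigma_j .
\end{equation}
Let $X$ be a smooth tangent field on $S^2$. Testing $\Div T(u)=0$ with $r\eta(r)X(\theta)$, where $\eta\in C_c^\infty(0,\infty)$, gives $\int_{S^2}T(\varphi):\nabla X=-2\lambda\int_{S^2}\varphi\cdot\partial_X\varphi$. Arguing as for \eqref{eq:double}, with the heat kernel as mollifier, we obtain
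\begin{equation}\label{eq:sphere}
\Big|\sum_j\iint k_X\,d\sigma_j\,d\sigma_j\Big|=4\pi\lambda\Big|\int\varphi\cdot\partial_X\varphi\Big|\le C\sqrt\lambda\,E\,\|X\|_\infty .
\end{equation}

We now approximate the logarithm by a sum of kernels $k_X$. Let $\omega=\sum_js_j|\sigma_j|$, a measure of mass $S$. For each dyadic $r\le1$, choose centers successively: each center $a$ maximizes $\omega(\overline B_r(a))$ among the points at distance at least $8r$ from the previous centers. Call $r$ \emph{good for $x$} if some center lies within $2r$ of $x$, and \emph{bad} otherwise. The first center $a$ with $|x-a|<8r$ satisfies $\omega(\overline B_r(a))\ge\omega(\overline B_r(x))$. If $r$ is bad for $x$, these two balls are disjoint, so
\begin{equation}\label{eq:bad}
\omega(\overline B_{9r}(x))\ge2\,\omega(\overline B_r(x)).
\end{equation}

Let $\chi$ be a cutoff equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Summing over the centers at scale $r$, define the tangent field
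\[
X_r(x)=\sum_a\chi(|x-a|/r)\,\big((a\cdot x)x-a\big).
\]
Then $|X_r|\le Cr$ and $|k_{X_r}(x,y)|\le C\min\{1,r/|x-y|\}$. If $r\ge|x-y|$ is good for $x$, with center $a$, then $k_{X_r}(x,y)=\frac12a\cdot(x+y)=1+O(r^2)$. Hence
\[
\Big|\sum_rk_{X_r}(x,y)-\log_2\frac1{|x-y|}\Big|\le C+C\,\#\{r\ge|x-y|: r\text{ is bad for }x\}.
\]
Together with \eqref{eq:green} and \eqref{eq:sphere}, this gives
\[
E\le C\sqrt\lambda\,E+CS+C\sum_j\int\sum_{r\text{ bad for }x}|\sigma_j|(\overline B_r(x))\,d|\sigma_j|(x).
\]
By \eqref{eq:bad}, the $l$-th largest bad radius satisfies $\omega(\overline B_r(x))\le2^{1-l/4}S$. For $s_j>0$, the inner sum is therefore at most
\[
\sum_l\min\{s_j,2^{1-l/4}S/s_j\}\le Cs_j\big(1+\log(S/s_j^2)\big).
\]
By Jensen's inequality, $\sum_js_j^2\log(S/s_j^2)\le S\log N$. Using \eqref{eq:S}, we conclude that $1\le C\sqrt\lambda+C\lambda Q^2\log N$.
\end{proof}

Let $\alpha<1$ be half of the lower bound in Proposition \ref{prop:cone3}. We claim that there is $r_0=r_0(n,Q)>0$ such that every $u\in\cS(B_1)$ satisfies $\Theta(B_r)\le r^{2\alpha}\Theta(B_1)$ for some $r\in[r_0,\frac12]$. If not, Lemma \ref{lem:comp} gives $u\in\cS(B_1)$ with $\Theta(B_r)\ge r^{2\alpha}$ for all $r\le\frac12$. Then $0\in\spt\Delta u$, and \eqref{eq:point} gives $\beta(0)\le\alpha$, which contradicts the proposition. Iterating the claim gives $\Theta(B_r)\le Cr^{2\alpha}\Theta(B_1)$, and Theorem \ref{thm:3d} follows.\qed

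\section{Examples of small degree: proof of Theorem \ref{thm:ex}}

We glue many sheets in a ring, each one to the next along a thin cone. The outer variation vanishes by construction, and symmetry makes the inner variation vanish. By adding a dummy variable we may assume $m=2d+1$. Write $x=(x_0,z_1,\dots,z_d)\in\R\times\C^d$.

\subsection{Construction}
Let $k$ be large. By Bertrand's postulate there are distinct odd primes $k_1,\dots,k_d\in[k,2^dk]$. Put $q=k_1\cdots k_d$ and $\omega=e^{2\pi i/q}$. Let $\gamma$ be the rotation $z_l\mapsto e^{\pi i(k_l-1)/k_l}z_l$, $l=1,\dots,d$. It generates the cyclic group $\mathbb Z_{k_1}\times\dots\times\mathbb Z_{k_d}$, of order $q$. Let $\mathfrak R$ be the group of order $2^{d+1}$ generated by the reflections $x_0\mapsto-x_0$ and $z_l\mapsto\bar z_l$. Then $\mathfrak G=\{\gamma^j\sigma: j\in\mathbb Z_q,\ \sigma\in\mathfrak R\}$ is a reflection group. Consider the closed cone
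\[
P=\{x_0=0,\ |\arg z_l|\le\pi/k_l\ \text{ for all }l\}.
\]
It is the intersection of a mirror of $\mathfrak G$ with half-spaces bounded by mirrors.

Call a complex-valued Sobolev function $w$ \emph{compatible} if $w=\omega\,w\circ\gamma^{-1}$ on $P$, in the sense of traces. Let $\varphi$ minimize the Rayleigh quotient among compatible functions on $S^{m-1}$, and let $\lambda$ be the minimum. No nonzero constant is compatible, so $\lambda>0$. Define $\beta>0$ by $\beta(\beta+m-2)=\lambda$, and put $v=r^\beta\varphi$. Integrating in polar coordinates gives
\begin{equation}\label{eq:harm}
\int Dv\cdot Dw=0\qquad\text{for all compatible }w\in W^{1,2}(\R^m,\C)\text{ with compact support},
\end{equation}
where we use the real inner product on $\C$. Set $v_j=\omega^j\,v\circ\gamma^{-j}$ for $j\in\mathbb Z_q$, so that $v_j=v_{j+1}$ on $\gamma^jP$. Define
\[
f=\sum_{\sigma\in\mathfrak R}\sum_{j\in\mathbb Z_q}\Big(\dirac{\operatorname{Re}v_j\circ\sigma}+\dirac{\operatorname{Im}v_j\circ\sigma}\Big).
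\]
This map is nonzero, homogeneous of degree $\beta$, and has $2^{d+2}q$ values.

\subsection{Stationarity}
Given a scalar test function $\psi$, let $w_j=\psi(x,\operatorname{Re}v_j)+i\,\psi(x,\operatorname{Im}v_j)$. Then $w_j=w_{j+1}$ on $\gamma^jP$, so $w=\sum_j\omega^{-j}w_j\circ\gamma^j$ is compatible. By \eqref{eq:harm},
\[
\sum_j\int Dv_j\cdot Dw_j=\int Dv\cdot Dw=0 .
\]
This is \eqref{eq:outer} for the sheets with $\sigma=\mathrm{id}$. The other values of $\sigma$ follow by a change of variables.

Next let $Y$ be a smooth, compactly supported, $\mathfrak G$-equivariant vector field. Its flow $\Phi_t$ commutes with $\mathfrak G$. It therefore preserves every mirror and each of its sides, and hence preserves $P$. So $v\circ\Phi_t-v$ is compatible. By \eqref{eq:harm}, the energy of $v\circ\Phi_t$ on a large ball is minimal at $t=0$. Thus $\int T(v):DY=0$. For an arbitrary test field $X$, we conclude that
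\[
\int T(f):DX=\sum_{\sigma\in\mathfrak G}\int T(v\circ\sigma):DX=\int T(v):D\Big(\sum_{\sigma\in\mathfrak G}\sigma X\circ\sigma^{-1}\Big)=0 .
\]

\subsection{The degree}
Let $\Sigma=S^{m-1}\cap\{x_0=0,\ z_l\in[0,\infty)\text{ for all }l\}$. It lies in a great sphere of codimension $d+1$ in $S^{m-1}$, and $\dist(\Sigma,-\Sigma)\ge\sqrt2$. On the unit sphere, $P$ lies within $C/k$ of $\Sigma$, and $\gamma^{-1}P$ lies within $C/k$ of $-\Sigma$.

Let $\chi$ be a cutoff function of $\dist(\cdot,\Sigma)$. We take it linear between $C/k$ and $2C/k$ if $d\ge2$, and logarithmic between $C/k$ and $1$ if $d=1$. Then $\chi=1$ on $P$ and $\chi=0$ on $\gamma^{-1}P$, and
\[
\int_{S^{m-1}}|\nabla\chi|^2\le\begin{cases}C/\log k&\text{if }d=1,\\ Ck^{1-d}&\text{if }d\ge2.\end{cases}
\]
The function $1+(\omega-1)\chi$ is compatible and has modulus at least $1/2$. Hence
\[
\beta\le\lambda\le Cq^{-2}\int_{S^{m-1}}|\nabla\chi|^2 .
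\]
Given a large $Q$, choose $k$ comparable to $Q^{1/d}$ with $2^{d+2}q\le Q$, and add to $f$ the required number of zero sheets. Since $q$ is comparable to $Q$, the bounds of Theorem \ref{thm:ex} follow.\qed

\end{document}
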